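\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\RR}{\mathrm{R}}
\newcommand{\GC}{\mathrm{GC}}
\def\A{\mathbb A}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\N{\mathbb N}
\def\LL{\mathbb L}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\cF{\mathcal F}\def\cH{\mathcal H}
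\def\cI{\mathcal I}\def\cJ{\mathcal J}\def\cL{\mathcal L}\def\cQ{\mathcal Q}
\def\cU{\mathcal U}\def\kp{\mathfrak p}\def\km{\mathfrak m}

\begin{document}

\title{On the field of meromorphic functions on a Stein threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the field of meromorphic functions on a connected normal Stein
threefold has cohomological dimension $3$, and that its Galois cohomology is
computed by the singular cohomology of Zariski-open subsets. This extends
theorems of Benoist from surfaces to threefolds, at all primes, and yields
uniform period-index bounds. In arbitrary dimension, we reduce both statements
to a boundedness property of power series fields. We also show that the case of
dimension $4$ contains an instance of Serre's question on $C_3$ fields.
\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a connected normal Stein space of dimension $n$, and let $\cM(S)$ be
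its field of meromorphic functions. Although this field has infinite
transcendence degree when $n>0$, one may hope that its Galois cohomology
resembles that of the function field of a complex algebraic variety of dimension
$n$. Benoist \cite{Be2} confirmed this for $n=2$. The purpose of this article is
to treat the case $n=3$, and to identify what is missing in higher dimensions.

\subsection{Cohomological dimension}

The equality $\cd(\cM(S))=n$ is due to M.~Artin for $n=1$ (see
\cite[Proposition 3.7]{Gu}) and to Benoist for $n=2$ \cite[Theorem 0.1]{Be2}.
Its analogue for germs of meromorphic functions along a Stein compact set holds
for all $n$ \cite[Theorem 0.4]{Be1}. Our main result requires no compactness.

\begin{thm}[Theorem \ref{cd3}]\label{A}
The field of meromorphic functions on a connected normal Stein threefold has
cohomological $p$-dimension $3$ for every prime $p$.
\end{thm}

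Theorem \ref{real} is a variant for threefolds with an antiholomorphic
involution.

\subsection{The period-index problem}

Our method also bounds the degrees of splitting fields, independently of the
threefold.

\begin{thm}[Theorem \ref{pi}]\label{B}
For each prime $p$, there is an integer $c(p)$ with the following property. If
$S$ is a connected normal Stein threefold and $k\geq1$, every class in
$H^k(\cM(S),\Z/p)$ dies in an extension of degree $\leq p^{c(p)}$. In addition,
$\ind(\eta)$ divides $\per(\eta)^{c(p)}$ for all $p$-primary
$\eta\in\Br(\cM(S))$.
\end{thm}

\subsection{A generic comparison theorem over Stein threefolds}

A scheme $X$ of finite presentation over $\cO(S)$ has an analytification
$X^{\an}$ (see \cite[\S1.2]{Be2}). We denote by $\GC(n)$ the following
assertion.

\smallskip
\noindent\emph{For every reduced Stein space $S$ of dimension $\leq n$, every
$\cO(S)$-scheme $X$ of finite presentation, every constructible \'etale sheaf
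$\LL$ on $X$ and every $k\geq0$, the map
\begin{equation}\label{gc}
\colim_a H^k_{\et}(X_{\cO(S)[1/a]},\LL)\longrightarrow
\colim_a H^k\big((X_{\cO(S)[1/a]})^{\an},\LL^{\an}\big)
\end{equation}
is bijective, the colimits being over the nonzerodivisors $a\in\cO(S)$.}
\smallskip

Benoist proved $\GC(2)$ in \cite[Theorem 0.12]{Be2} and asked whether the
restriction on the dimension is needed. He later compared the \'etale cohomology
of $\cO(S)$ itself with the cohomology of $S$, in every finite dimension
\cite[Theorem 1.2]{Be3} (see \cite{BH} for degree $2$). That theorem does not
apply to classes that ramify along $\{a=0\}$, and the question is recorded as
open in \cite[\S1.3]{Be3}.

\begin{thm}[Theorem \ref{gc3}]\label{C}
The assertion $\GC(3)$ is true.
\end{thm}

\subsection{Higher dimensions}\label{higher}

Fix a prime $p$. We call a field $K$ \emph{$N$-bounded at $p$} if, for all finite
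extensions $L/K$ and all $k\geq1$, each class of $H^k(L,\Z/p)$ dies in an
extension of $L$ of degree $\leq N$. A collection of fields is \emph{bounded at
$p$} if a single $N$ works for all of them. Such higher period-index bounds are
studied in \cite{Kr,HHK}.

Let $\cF_n$ be the collection of the fields $\Frac\,\cM(Z)[[t_1,\dots,t_c]]$,
where $Z$ is a reduced irreducible Stein space with $\dim Z<n$, and where
$0\leq c\leq n-\dim Z$.

\begin{thm}[Theorem \ref{crit}]\label{D}
If $\cF_n$ is bounded at every prime, then $\GC(n)$ holds.
\end{thm}

We verify this hypothesis for $n=3$. We do not prove that $\cd(\cM(S))=n$ when
$n\geq4$. The next result shows that this would require progress on purely
algebraic problems.

\begin{thm}[Propositions \ref{lower} and \ref{unif}]\label{E}
Let $S$ be a connected normal Stein space of dimension $n\geq1$, and let $K$ be
a nonprincipal ultrapower of $\C(x_1,\dots,x_{n-1})$ indexed by $\N$. Then
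$\cd_p(\cM(S))\geq1+\cd_p(K)$ for all $p$. Moreover, $\GC(n)$ implies that the
function fields of complex varieties of dimension $n-1$ are bounded at all $p$.
\end{thm}

The field $K$ is $C_{n-1}$. Serre asked whether $C_r$ fields have cohomological
dimension $\leq r$ \cite[II.4.5]{Se}. This is known for $r\leq2$ and open in
general (see \cite{GK}), and the bounds on $\cd_p$ given in \cite{KM} grow with
$p$. For $n=4$, we know neither whether $\cd(K)=3$ nor whether function fields
of threefolds are bounded at all primes.

\subsection{Proof of the comparison theorem}

As in \cite{Be2}, the task is to kill a class $\alpha\in H^k(S\setminus Z,\Z/p)$
on a finite covering of $S$. We first extend $\alpha$ across $Z$, one dimension
at a time. Once $Z$ is empty, \cite{Be3} applies.

The obstruction along one component of $Z$ is a local cohomology class of a
noetherian local ring. There are infinitely many components, with singularities
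of unbounded complexity, and one covering must kill all the obstructions at
once. To achieve this, we prove that \'etale cohomology commutes with infinite
products of noetherian rings whose dimensions and residue fields are bounded
(Proposition \ref{prod}). The formal gluing theorem of Fujiwara and Gabber then
assembles the obstructions into a single \'etale class over a localization of
$\cO(S)$.

\subsection{Structure of the article}

Products of rings are studied in Section \ref{s1}. Sections \ref{s2} and
\ref{s3} show that $\cF_3$ is bounded. Section \ref{s4} carries out the
extension procedure, Section \ref{s5} deduces the comparison theorem, and
Section \ref{s6} contains the applications.

\subsection{Conventions}

A prime $p$ is fixed. Except in \S\ref{sreal}, all rings are $\C$-algebras. We
write $H^k(-)$ for cohomology with coefficients in $\Z/p\simeq\mu_p$; for rings
and schemes, this is \'etale cohomology. Cohomology with supports in $V(I)$ is
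denoted by $H^k_I$. Complex spaces are Hausdorff and second-countable, and may
be nonreduced. For $g\in\cO(S)$, we set $S_g:=\{g\neq0\}$. We cite
\cite{Be1,Be2} with the numbering of their arXiv versions.

\section{\'Etale cohomology of infinite products}\label{s1}

\subsection{Generalities}

Besides the compatibility of \'etale cohomology with filtered colimits of rings,
we use two theorems that are valid without noetherian hypotheses.

\begin{enumerate}
\item[(G)] If $(B,I)$ is a henselian pair, then $H^k(B)\simeq H^k(B/I)$ for all
$k$ (Gabber \cite{Ga}). Recall that any product of henselian pairs is henselian
\cite[Tag 0ATD]{SP}.
\item[(F)] Let $B\to B'$ be a ring map and $I\subset B$ a finitely generated
ideal such that $B/I^l\simeq B'/I^lB'$ for all $l$. Then
$H^k_I(B)\simeq H^k_{IB'}(B')$ for all $k$ (Fujiwara--Gabber \cite{Fu}, and
Bhatt--Mathew \cite[\S1.3]{BM} in this generality).
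\end{enumerate}

We say that a $B$-algebra $B'$ is a \emph{finite cover} if it is finite of
finite presentation and $\Spec(B')\to\Spec(B)$ is onto. The next lemma is
standard.

\begin{lem}\label{alg}
Let $I\subset B$ be a finitely generated ideal, and fix $g\in B$ and $k\geq1$.
Any class in $H^k_I(B[1/g])$ dies after base change to some finite cover of $B$.
\end{lem}

\begin{proof}
A limit argument reduces us to the case where $B$ is of finite type over $\C$.
Treating its irreducible components separately, we may assume that it is a
domain. Let $B^+$ be its integral closure in an algebraic closure of $\Frac(B)$.
A nonempty open subset of $\Spec(B^+)$ is irreducible with strictly henselian
local rings, so its cohomology is $\Z/p$ in degree $0$. Hence
$H^k_{IB^+}(B^+[1/g])=0$. To conclude, write $B^+$ as the union of its finite
$B$-subalgebras.
\end{proof}

\subsection{Products of noetherian rings}

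A limit argument shows that algebraic extensions of an $N$-bounded field are
$N$-bounded.

\begin{prop}\label{prod}
Let $(B_i)$ be a family of noetherian rings of dimension $\leq d$. Assume that
the residue fields of all the $B_i$, at all their prime ideals, are $N$-bounded
at $p$. Then $H^k(\prod_iB_i)\to\prod_iH^k(B_i)$ is bijective for all $k$.
\end{prop}

\begin{proof}
We must show that the cone $C(B_\bullet)$ of
$\RR\Gamma(\prod B_i)\to\prod\RR\Gamma(B_i)$ is zero.

\emph{Step 1: each $B_i$ is a finite product of fields.} After reindexing, the
$B_i$ are fields. Set $B:=\prod B_i$ and consider
$\pi:\coprod\Spec(B_i)\to\Spec(B)$. By \cite[Lemmas 3.3 and 3.10]{Be2}, an affine
\'etale $B$-scheme has the form $\Spec(\prod_jL_j)$, where each $L_j$ is a finite
extension of some $B_i$, and its pull-back by $\pi$ is $\coprod_j\Spec(L_j)$.
These two schemes have the same idempotents, so $\pi_*\Z/p=\Z/p$.

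Take $(\alpha_j)\in\prod H^k(L_j)$ with $k\geq1$. Each $\alpha_j$ dies in an
extension of degree $\leq N$, and therefore in an \'etale algebra of degree
exactly $N!$. As $L_j$ is infinite, this algebra can be written $L_j[x]/(P_j)$
with $P_j$ monic. The polynomial $(P_j)_j$ defines a surjective finite \'etale
covering of $\Spec(\prod L_j)$ that kills $(\alpha_j)$. Thus $\RR^k\pi_*\Z/p=0$,
and $C(B_\bullet)=0$.

\emph{Step 2: the general case.} We use induction on $d$, starting with $d=-1$,
where all the rings are zero. By (G), applied to the product of the nilradicals,
we may assume that the $B_i$ are reduced.

Choose nonzerodivisors $f_i\in B_i$, and let $B_i'$ be the henselization of
$B_i$ along $(f_i)$. It is noetherian of dimension $\leq d$, its residue fields
are algebraic over those of $B_i$, and $f_i$ lies in its Jacobson radical. The
rings $B_i/(f_i)$ and $B_i'[1/f_i]$ thus have dimension $<d$. By (G) and
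induction,
\begin{equation}\label{van}
C(B'_\bullet)\simeq C(B_\bullet/(f_\bullet))=0\quad\text{and}\quad
C(B'_\bullet[1/f_\bullet])=0.
\end{equation}
For a family $\nu=(\nu_i)$ of positive integers, set $f^\nu:=(f_i^{\nu_i})_i$.
Then
\begin{equation}\label{loc}
\colim_\nu\Big(\prod B_i\Big)[1/f^\nu]=\prod B_i[1/f_i],
\end{equation}
and this formula holds for any rings and any elements $f_i$. Apply (F) to
$\prod B_i\to\prod B_i'$ and the ideal $(f^\nu)$, and pass to the colimit over
$\nu$. Apply (F) also to each map $B_i\to B'_i$. Comparing the resulting
cartesian squares of complexes gives a distinguished triangle
$$C(B_\bullet)\to C(B'_\bullet)\oplus C(B_\bullet[1/f_\bullet])\to
C(B'_\bullet[1/f_\bullet]).$$
By (\ref{van}), the map $C(B_\bullet)\to C(B_\bullet[1/f_\bullet])$ is an
isomorphism. Taking the colimit over all choices of $(f_i)$, we get
$C(B_\bullet)\simeq C(K_\bullet)$, where $K_i$ is the total ring of fractions of
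$B_i$. Step 1 concludes.
\end{proof}

\begin{cor}\label{prodloc}
Assume moreover that the $B_i$ are local, with maximal ideals $\km_i$. Every
element of $\prod_iH^k_{\km_i}(B_i)$ comes from $H^k_J(\prod_iB_i)$, for some
finitely generated ideal $J$ such that each $JB_i$ is $\km_i$-primary.
\end{cor}

\begin{proof}
We may assume that $d\geq1$. Let $f_{1,i},\dots,f_{d,i}$ generate an
$\km_i$-primary ideal, and set $J_\nu:=(f_1^\nu,\dots,f_d^\nu)$. Cohomology with
supports in $V(J_\nu)$ is computed by the finite \v Cech diagram formed by the
cohomologies of the localizations at $\prod_{j\in T}f_j^\nu$, for
$T\subset\{1,\dots,d\}$. Use (\ref{loc}), and apply Proposition \ref{prod} to the
families $(B_i[1/\prod_{j\in T}f_{j,i}])_i$. This yields
$\colim_\nu H^k_{J_\nu}(\prod B_i)\simeq\prod H^k_{\km_i}(B_i)$.
\end{proof}

\section{Curves over fields of meromorphic functions in one variable}\label{s2}

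In this section, $\Gamma$ is a connected noncompact Riemann surface and
$\kappa:=\cM(\Gamma)$. Finite extensions of $\kappa$ are fields of the same kind
\cite[\S1.1]{Be2}, and $\cd(\kappa)=1$. For $s\in\Gamma$, let $\kappa_s$ be the
field of meromorphic germs at $s$, with completion
$\hat\kappa_s\simeq\C((u))$.

\subsection{A Hasse principle}

\begin{lem}\label{hasse}
Let $P$ be a torsor under an abelian variety $J$ over $\kappa$. If
$P(\hat\kappa_s)\neq\varnothing$ for all $s\in\Gamma$, then
$P(\kappa)\neq\varnothing$.
\end{lem}

\begin{proof}
Let $\cJ$ be the sheaf on $\Gamma$ whose sections on a connected open set $V$
are $J(\cM(V))$. By \cite{Gr}, one has $P(\kappa_s)\neq\varnothing$ for all $s$.
The meromorphic points of $P$ thus form a $\cJ$-torsor, and it suffices to prove
that $H^1(\Gamma,\cJ)=0$.

Outside a closed discrete set $\Delta$, the variety $J$ defines a holomorphic
family of complex tori, and $\cJ$ is its sheaf of sections. Near $s\in\Delta$,
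the N\'eron model of $J$ over $\cO_{\Gamma,s}$ extends it to a holomorphic family
of commutative Lie groups. The Lie algebras form a locally free coherent sheaf
$\cL$ on $\Gamma$. The map $\exp:\cL\to\cJ$ is onto over
$\Gamma\setminus\Delta$, where its kernel is a local system $\Lambda$. Since
$H^1(\Gamma,\cL)=0$ and since sheaves supported on $\Delta$ are acyclic,
$H^1(\Gamma,\cJ)$ is a subquotient of $H^2(\Gamma,j_!\Lambda)$, where $j$ is the
inclusion of $\Gamma\setminus\Delta$.

Let $\Gamma'$ be the complement of small disjoint open discs around the points
of $\Delta$. By Poincar\'e duality, the group
$H^2(\Gamma,j_!\Lambda)=H^2(\Gamma',\partial\Gamma',\Lambda)$ is the
Borel--Moore homology group $H_0^{\mathrm{BM}}(\Gamma',\Lambda)$. It vanishes
because $\Gamma'$ is connected and noncompact.
\end{proof}

\subsection{Splitting Brauer classes on spectral curves}

\begin{prop}\label{curves}
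Function fields of curves over $\kappa$ are $p^3$-bounded at $p$.
\end{prop}

\begin{proof}
Such fields have cohomological dimension $\leq2$, and classes of degree $1$ die
in extensions of degree $p$. As we may replace $\kappa$ with a finite extension,
it is enough to split a class of $\Br(\kappa(C))[p]$, where $C$ is a smooth
projective geometrically connected curve over $\kappa$.

Extract the $p$-th root of a function having many simple zeros, including all
the points where the class ramifies. After this, $C$ has genus $g\geq2$ and the
class is unramified, so it comes from some $\alpha\in H^2(C)$. A second
geometrically connected covering of degree $p$ kills the image of $\alpha$ in
$H^2(C_{\bar\kappa})$. By the Hochschild--Serre spectral sequence, we now have
$\alpha\in H^1(\kappa,J[p])$, where $J:=\Pic^0(C)$.

We will find a smooth geometrically connected covering $Y\to C$ of degree $p$
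such that $\alpha$ dies in $H^1(\kappa,\Pic^0(Y))$. This suffices, because
$\Br(Y)=H^1(\kappa,\Pic(Y_{\bar\kappa}))$.

Let $U$ be the moduli space of stable bundles of rank $p$ and degree
$-p(p-1)(g-1)$ on $C$, and let $U_0\subset U$ be the locus where the determinant
is $\omega_C^{-p(p-1)/2}$. Both are smooth, quasi-projective and geometrically
irreducible, and $U_0$ is geometrically unirational. We use the following facts
from \cite{Hi,BNR}. The characteristic polynomial map
$$h:T^*U\to\A:=\bigoplus_{j=1}^pH^0(C,\omega_C^j)$$
is dominant. For $b$ in a dense open subset $\A^\circ$ of $\A$, the spectral
curve $\pi:Y_b\to C$ is a smooth geometrically connected covering of degree $p$,
and $L\mapsto\pi_*L$ identifies an open subset of $\Pic^0(Y_b)$ with
$h^{-1}(b)$.

The group $J[p]$ acts by tensor product on $U_0$, on $T^*U$ and on
$\Pic^0(Y_b)$. The map $h$ is invariant, and the above identification is
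equivariant by the projection formula. Twist these varieties by a cocycle
representing $\alpha$, and indicate this by a superscript. This cocycle factors
through a finite extension of $\kappa$, so it is trivial over $\hat\kappa_s$ for
all $s$ outside a nonempty closed discrete set $\Delta$.

Fix $s\in\Delta$. A smooth projective model of $U_0^\alpha$ is rationally
connected, so it has a $\hat\kappa_s$-point \cite[Th\'eor\`eme 7.5]{CT}. On a
smooth connected variety, the $\hat\kappa_s$-points are Zariski-dense as soon as
they exist. Hence $U_0^\alpha$ has a $\hat\kappa_s$-point, and so has
$(T^*U)^\alpha$, by means of the zero section. By density again, there is such a
point above $\A^\circ$ at which $h$ is smooth. The implicit function theorem
shows that $h((T^*U)^\alpha(\hat\kappa_s))$ contains a nonempty open subset
$\Omega_s$ of $\A^\circ(\hat\kappa_s)$.

By the theorems of Mittag-Leffler and Weierstrass, some $b\in\A(\kappa)$ lies in
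$\Omega_s$ for all $s\in\Delta$. The torsor $\Pic^0(Y_b)^\alpha$ then has a
$\hat\kappa_s$-point for every $s\in\Gamma$. It is trivial by Lemma \ref{hasse},
so we may take $Y:=Y_b$.
\end{proof}

\section{Power series fields}\label{s3}

The goal of this section is Theorem \ref{F3}. Until \S\ref{sF3}, we let
$(R,\km)$ be a complete noetherian local domain of dimension $c$, with fraction
field $K$ and residue field $\kappa$. We assume that
\begin{equation}\label{cases}
\kappa=\C\text{ and }c\in\{2,3\},\qquad\text{or}\qquad
\kappa=\cM(\Gamma)\text{ and }c=2,
\end{equation}
where $\Gamma$ is as in Section \ref{s2}. The normalization of $R$ in a finite
extension of $K$ is a ring of the same kind.

A \emph{model} is a regular scheme $X$ that is projective and birational over
$\Spec(R)$. It is \emph{good} if its special fiber is a Cartier divisor $F$ whose
reduction $X_0$ has strict normal crossings. By Hironaka's theorem, every model
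is dominated by a good one.

\subsection{Killing ramification}

The following argument is of a familiar type; see \cite{Pi} for function fields.

\begin{lem}\label{ram}
After an extension of $K$ of degree $\leq p^{36}$, a given class
$\alpha\in H^k(K)$ comes from $H^k(X)$ for some good model $X$.
\end{lem}

\begin{proof}
Choose a model $X$ and a strict normal crossings divisor $D$ such that $\alpha$
comes from $H^k(X\setminus D)$. After blowing up the strata of $D$ in order of
increasing dimension, $D$ is a union of $c$ regular, possibly disconnected,
divisors $D_j$.

A line bundle on $X$ is trivial near any finite set. Applying this to the generic
points of successive complements, we see that it is trivial on each of $c+1$
open sets covering $X$. So there are $f_{j,0},\dots,f_{j,c}\in K^*$ such that, at
each point of $X$, one of them is a local equation of $D_j$. Adjoin $p$-th roots
of these $c(c+1)$ functions to $K$. Choose a model $X'$ of the new field with a
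morphism $\rho:X'\to X$, such that $D':=\rho^{-1}(D)$ has strict normal crossings
support.

Let $j$ and $j'$ be the inclusions of $X\setminus D$ and $X'\setminus D'$. By
purity \cite[XIX]{SGA4}, the stalks of $\RR^qj_*\Z/p$ are spanned by products of
$q$ Kummer classes of local equations of the $D_j$. Therefore
$\rho^*\RR^qj_*\Z/p\to\RR^qj'_*\Z/p$ is zero for $q>0$. Consequently, if $\alpha$
lies in the $r$-th step of the Leray filtration of $H^k(X\setminus D)$ with
$r<k$, then $\rho^*\alpha$ lies in the $(r+1)$-st step for $X'\setminus D'$.

As $\RR^qj_*\Z/p=0$ for $q>c$, at most $c$ iterations bring $\alpha$ into the
$k$-th step, which is the image of the cohomology of the model. We then pass to
a good model. The total degree is at most $p^{c^2(c+1)}\leq p^{36}$.
\end{proof}

\subsection{Classes of degree at least three}

Here we use an affine Lefschetz argument, as in the work of Saito and Sato
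\cite{SS}.

\begin{lem}\label{deg3}
If $X$ is a good model and $k\geq3$, the map $H^k(X)\to H^k(K)$ is zero.
\end{lem}

\begin{proof}
By Bertini's theorem over $\kappa$, there is a hyperplane section $H\subset X$
that is transverse to all the strata of $X_0$. Let $j$ and $j_0$ be the
inclusions of $X\setminus H$ in $X$ and of $X_0\setminus H$ in $X_0$. Consider
the base change map $(\RR j_*\Z/p)|_{X_0}\to\RR j_{0*}\Z/p$. At a point of
$H\cap X_0$, both stalks have a basis consisting of $1$ and of the Kummer class
of an equation of $H$. This follows from purity on $X$, and from the fact that
$X_0$ is \'etale-locally $(H\cap X_0)\times\A^1$. So the map is an isomorphism,
and proper base change gives $H^k(X\setminus H)\simeq H^k(X_0\setminus H)$. The
$\kappa$-variety $X_0\setminus H$ is affine of dimension $c-1$, so its
cohomological dimension is at most $c-1+\cd(\kappa)\leq2$.
\end{proof}

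\subsection{Classes of degree two}

A class $\alpha\in H^2(X)$ defines a $\mu_p$-gerbe over $X$. A \emph{twisted
bundle} is a vector bundle of weight $1$ on this gerbe (see \cite{Li}). Over a
field, twisted bundles are classified by their ranks, which are the multiples of
the index. If $E$ is a twisted bundle, its sheaf $\End_0(E)$ of traceless
endomorphisms is an ordinary bundle, and so is $\det(E)$ if $E$ has rank $p$.

The idea of removing obstructions by elementary transformations is due to de
Jong \cite{dJ}. We need a version in which the bundle is prescribed on a curve.

\begin{lem}\label{surf}
Let $Y$ be a smooth projective complex surface with a $\mu_p$-gerbe, and let
$N_1,\dots,N_l$ be line bundles on $Y$. Let $C\subset Y$ be a reduced, possibly
empty, curve, and let $V$ be a twisted bundle of rank $p$ on $C$ with trivial
determinant. Then there is a twisted bundle $E$ of rank $p$ on $Y$ with trivial
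determinant, such that $E|_C\simeq V$ and $H^2(Y,\End_0(E)\otimes N_j)=0$ for
all $j$.
\end{lem}

\begin{proof}
Set $N_j':=\omega_Y\otimes N_j^{-1}$. As period equals index over $\C(Y)$
\cite{dJ}, and as reflexive sheaves on $Y$ are locally free, there is a twisted
bundle $E_0$ of rank $p$ on $Y$. Tensor it with a very positive line bundle,
which does not change $\End_0(E_0)$, and set $M:=\det(E_0)$. We may thus assume
that $V^\vee\otimes E_0|_C$ is globally generated, that $M(-C)$ is very ample
with $H^1(Y,M(-C))=0$, and that
\begin{equation}\label{neg}
H^0(Y,\End_0(E_0)\otimes N'_j\otimes M^{-1})=0\quad\text{for all }j.
\end{equation}

For a general $\psi:V\to E_0|_C$, the section $\det(\psi)$ of $M|_C$ has only
simple zeros, located at smooth points of $C$. By Bertini's theorem, a general
lift of it to $H^0(Y,M)$ defines a smooth curve $D$ that is transverse to $C$.
For $x\in D\cap C$, let $W_x\subset E_0(x)$ be the image of $\psi(x)$. It is a
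hyperplane.

By (\ref{neg}), a nonzero element of
$\Theta_j:=H^0(Y,\End_0(E_0)\otimes N_j')$ is nonzero, hence nonscalar, at
infinitely many points of $D$. As the $\Theta_j$ are finite-dimensional, we can
choose hyperplanes $W_x\subset E_0(x)$ at finitely many further points $x\in D$
so that no nonzero element of any $\Theta_j$ preserves all of them.

By Tsen's theorem, $D$ carries twisted line bundles. Let $Q$ be one whose degree
is very large on each component. Then
\begin{equation}\label{pos}
\Hom(Q(-D),E_0|_D\otimes N_j')=0\quad\text{for all }j.
\end{equation}
Moreover, since $p\geq2$ and $D$ is a curve, a general map $q:E_0|_D\to Q$ with
kernel $W_x$ at all the chosen points is surjective. Set $W:=\ker(q)$ and
$E:=\ker(E_0\to Q)$. Then $E$ is a twisted bundle with
$\det(E)=M(-D)\simeq\cO_Y$. By transversality,
$E|_C=\ker(E_0|_C\to Q|_{C\cap D})=\psi(V)\simeq V$.

Finally, take $\theta\in H^0(Y,\End_0(E)\otimes N_j')$. We have inclusions
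$E(-D)\subset E_0(-D)\subset E$, with successive quotients $Q(-D)$ and $W$. The
map $Q(-D)\to W\otimes N_j'$ induced by $\theta$ vanishes by (\ref{pos}), so
$\theta$ preserves $E_0(-D)$. It is therefore an element of $\Theta_j$ that
preserves $E$, and hence all the $W_x$. Thus $\theta=0$, and Serre duality
concludes.
\end{proof}

\begin{lem}\label{deg2}
If $X$ is a good model and $\alpha\in H^2(X)$, then the index of $\alpha$ over
$K$ divides $p^3$.
\end{lem}

\begin{proof}
Let $F_1,\dots,F_m$ be the components of $X_0$. We construct compatible twisted
bundles of rank $p$ or $p^3$ on the divisors $lF$ for $l\geq1$. By Grothendieck's
existence theorem on the gerbe \cite[Theorem 1.4]{Ol}, they come from a twisted
bundle on $X$, which proves the lemma.

Suppose that $c=2$. By Tsen's theorem or by Proposition \ref{curves}, each curve
$F_i$ carries a twisted bundle of rank $p^3$. These bundles are isomorphic at the
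double points, so they glue to a twisted bundle on $X_0$. It lifts to all
thickenings, because the obstructions lie in coherent $H^2$ groups of a curve.

Suppose that $c=3$, so the $F_i$ are smooth projective complex surfaces. We claim
that there is a twisted bundle $E$ of rank $p$ on $X_0$, with trivial
determinant, such that
\begin{equation}\label{unob}
H^2(F_i,\End_0(E)\otimes\cO_X(-G')|_{F_i})=0
\end{equation}
for all $i$ and for the finitely many divisors $0\leq G'\leq F$. Assume that $E$
has been built on $F_1\cup\dots\cup F_{i-1}$. Apply Lemma \ref{surf} to $F_i$ and
to the reduced curve $C:=F_i\cap(F_1\cup\dots\cup F_{i-1})$. The trivializations
of the two determinants differ on $C$ by a locally constant function. Rescale the
isomorphism on $C$ by a $p$-th root of this function, and glue. The claim follows
by induction.

Refine the chain $X_0\leq F\leq2F\leq\cdots$ into steps of the form
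$G\leq G+F_i$. The obstruction to lifting our bundle from $G$ to $G+F_i$,
together with the trivialization of its determinant, lies in
$H^2(F_i,\End_0(E)\otimes\cO_X(-G)|_{F_i})$. Write $G=lF+G'$ with
$0\leq G'\leq F$. As $\cO_X(-F)=\km\cO_X$ is globally generated, $\cO_X(-G)$ is a
quotient of a sum of copies of $\cO_X(-G')$. Since $H^2$ is right exact on a
surface, the obstruction group vanishes by (\ref{unob}).
\end{proof}

\subsection{Boundedness}\label{sF3}

\begin{thm}\label{F3}
The collection $\cF_3$ of \S\ref{higher} is bounded at every prime $p$.
\end{thm}

\begin{proof}
Consider $\Frac\,\cM(Z)[[t_1,\dots,t_c]]$ with $\dim Z\leq2$ and
$c+\dim Z\leq3$. We may assume that $Z$ is normal. If $c=0$, the field is
$p$-bounded: this is clear if $\dim Z\leq1$, and follows from
\cite[Theorems 0.1 and 0.4]{Be2} (cohomological dimension $2$, and period equals
index) if $\dim Z=2$.

If $c=1$, a finite extension has the form $L((t))$ with $L$ finite over
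$\cM(Z)$. Since $H^k(L((t)))=H^k(L)\oplus(t)\cdot H^{k-1}(L)$, the field is
$p^2$-bounded.

If $c\geq2$, all finite extensions are fraction fields of rings satisfying
(\ref{cases}). By Lemmas \ref{ram}, \ref{deg3} and \ref{deg2}, the field is
$p^{39}$-bounded.
\end{proof}

\section{Killing ramified cohomology classes on Stein spaces}\label{s4}

In this section, $S$ is a Stein space of dimension $\leq n$ and $A:=\cO(S)$. We
rely on the following results, for which we refer to Benoist's articles.

\begin{enumerate}
\item[(S1)] For $K\subset S$ compact, the localization $A_K$ of $A$ at the
functions without zeros on $K$ is excellent, and in particular noetherian
\cite[Lemma 1.11]{Be1}.
\item[(S2)] Higher direct images of constructible sheaves by morphisms of
finitely presented $A$-schemes commute with analytification
\cite[Theorem 0.6]{Be1}.
\item[(S3)] If $A'$ is a finite cover of $A$, then $T:=\Spec(A')^{\an}$ is a
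Stein space that is finite and surjective over $S$, and $\cO(T)=A'$
\cite[Proposition 1.7]{Be2}.
\item[(S4)] The maps $H^k(A)\to H^k(S)$ are bijective \cite[Theorem 1.2]{Be3}.
\end{enumerate}

\subsection{Localization along an analytic subset}

Let $Z\subset S$ be a closed analytic subset of dimension $e$. Let $(Z_i)$ be its
irreducible components of dimension $e$, with ideal sheaves $\cI_i$. Set
$\kp_i:=\cI_i(S)$ and $\Sigma:=A\setminus\bigcup_i\kp_i$. An \emph{ideal of
definition} is a finitely generated ideal of $A$ whose zero set is $Z$.

We will use two consequences of Cartan's Theorem B. First,
$I=H^0(S,I\cO_S)$ for every finitely generated ideal $I\subset A$. Second:
\begin{enumerate}
\item[($*$)] A coherent sheaf whose support does not contain $Z_i$ is
annihilated by an element of $A\setminus\kp_i$. If its support contains none of
the $Z_i$, it is annihilated by an element of $\Sigma$.
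\end{enumerate}
Indeed, pick points $z_i\in Z_i$ outside the support. They form a closed discrete
set, so some global section of the annihilator equals $1$ at all of them.

\begin{lem}\label{semiloc}
Let $I$ be an ideal of definition.
\begin{enumerate}[(i)]
\item The ring $A_{\kp_i}$ is noetherian of dimension $\leq n-e$, with residue
field $\cM(Z_i)$.
\item For each $i$, there are $g\notin\kp_i$ and $\mu_i\geq1$ such that
$g\kp_i^{\mu_i}\subset I$.
\item The map $\Sigma^{-1}(A/I)\to\prod_i(A/I)_{\kp_i}$ is bijective.
\item Given integers $\nu_i\geq1$, there is an ideal of definition $I'$ such that
$I'A_{\kp_i}\subset\kp_i^{\nu_i}A_{\kp_i}$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Pick $s\in Z_i$. The local ring $A_{\{s\}}$ is noetherian by (S1), and it has
the same completion as $\cO_{S,s}$. It thus has dimension $\leq n$, and its
quotient by $\kp_i$ has dimension $e$. In addition, $A/\kp_i=\cO(Z_i)$.

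(ii) By R\"uckert's Nullstellensatz, $\cI_i^{\mu_i}\subset I\cO_S$ at a general
point of $Z_i$, for some $\mu_i$. Apply ($*$) to
$(\cI_i^{\mu_i}+I\cO_S)/I\cO_S$.

(iii) If $x\in A/I$ dies in every $(A/I)_{\kp_i}$, the support of the sheaf
$\cO_S\cdot x$ contains none of the $Z_i$. Injectivity follows from ($*$). For
surjectivity, set $\cQ_i:=\cO_S/(I\cO_S+\cI_i^{\mu_i})$. By the proof of (ii), one
has $\cQ_i(S)_{\kp_i}=(A/I)_{\kp_i}$. The sum $\bigoplus\cQ_i$ is locally finite,
hence coherent. Given $x_i\in A$ and $g_i\notin\kp_i$, the morphism
$(g_i)_i:\cO_S\to\bigoplus\cQ_i$ is onto at a general point of each $Z_i$. By
($*$), its cokernel is annihilated by some $g\in\Sigma$. Theorem B then provides
$y\in A$ with $g_iy=gx_i$ in $\cQ_i(S)$ for all $i$. So $y/g$ maps to
$(x_i/g_i)_i$.

(iv) The ideal sheaf $\cI_Z\cdot\prod_i\cI_i^{\nu_i}$ is coherent, with zero set
$Z$. By Theorem A and Baire's theorem, one can successively choose $n+1$ global
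sections of it whose common zero set is $Z$. Let $I'$ be the ideal they generate.
Let $J\subset\kp_i$ be a finitely generated ideal that generates $\cI_i$ at some
point of $Z_i$. Applying ($*$) to $\cI_i^{\nu_i}/J^{\nu_i}\cO_S$ shows that
$I'A_{\kp_i}\subset J^{\nu_i}A_{\kp_i}$.
\end{proof}

\subsection{Local cohomology along one component}

By Lemma \ref{semiloc} (ii), one has
$H^k_{\kp_i}(A_{\kp_i})=\colim_{g\notin\kp_i}H^k_I(A[1/g])$ for any ideal of
definition $I$. Analytification therefore gives a map, independent of $I$,
\begin{equation}\label{theta}
H^k_{\kp_i}(A_{\kp_i})\longrightarrow\colim_{g\notin\kp_i}H^k_{Z\cap S_g}(S_g).
\end{equation}

\begin{prop}\label{onecomp}
If $\GC(e)$ holds, then (\ref{theta}) is bijective.
\end{prop}

\begin{proof}
Let $\cH^q$ be the $q$-th \'etale local cohomology sheaf of $\Z/p$ along $V(I)$.
By (S2), applied to the inclusion of $\Spec(A)\setminus V(I)$, its
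analytification is the local cohomology sheaf $\cH^q_Z$ of $\Z/p$ along $Z$. For
$g$ sufficiently divisible, $V(I)$ and $V(\kp_i)$ coincide in $\Spec(A[1/g])$. In
view of the local-to-global spectral sequences, it suffices to show that
\begin{equation}\label{E2}
\colim_{g\notin\kp_i}H^r_{\et}(\Spec(\cO(Z_i)[1/g]),\cH^q)\longrightarrow
\colim_{g\notin\kp_i}H^r(Z_i\cap S_g,\cH^q_Z)
\end{equation}
is bijective for all $r$ and $q$. We do not claim that $\cH^q$ is constructible,
and we will replace it with a sheaf that is.

The sheaf $\cH_Z^q$ is constructible for an analytic stratification
\cite[\S8.5]{KS}. For $g$ sufficiently divisible, it is thus locally constant on
$Z_i\cap S_g$, which is a connected manifold. Let $K\subset S$ be a compact
neighborhood of a point of $Z_i$. By (S1) and
\cite[XIX, Th\'eor\`eme 5.1]{SGA4}, the restriction of $\cH^q$ to $\Spec(A_K)$ is
constructible. In particular, its stalk at $\kp_i$ is finite. After changing $g$,
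there are hence a finite locally constant sheaf $\LL$ on $\Spec(\cO(Z_i)[1/g])$
and a morphism $u:\LL\to\cH^q$ that is an isomorphism at $\kp_i$.

By constructibility, $u$ is an isomorphism on a nonempty open subset of
$\Spec(A_K/\kp_iA_K)$. As $K\cap Z_i$ has nonempty interior in $Z_i$, this subset
contains a point of $K\cap Z_i\cap S_g$. So $u^{\an}:\LL^{\an}\to\cH^q_Z$ is a
morphism of local systems on $Z_i\cap S_g$ that is bijective at one point, and
hence everywhere. Since the left-hand side of (\ref{E2}) only depends on the
restriction of $\cH^q$ to the point $\kp_i$, we may replace $\cH^q$ and $\cH^q_Z$
with $\LL$ and $\LL^{\an}$. Then (\ref{E2}) is bijective by $\GC(e)$, applied to
$Z_i$.
\end{proof}

\subsection{All components at once}

\begin{thm}\label{kill}
Assume that $\GC(n-1)$ holds and that $\cF_n$ is bounded at $p$. Let
$Z\subset S$ be a closed analytic subset of dimension $<n$, and fix
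$\alpha\in H^k(S\setminus Z)$ with $k\geq1$. There is a finite cover of $A$, with
analytification $\pi:T\to S$, such that $\pi^*\alpha=0$ in
$H^k(T\setminus\pi^{-1}(Z))$.
\end{thm}

\begin{proof}
We use induction on $e:=\dim Z$. If $Z$ is empty, combine (S4) with Lemma
\ref{alg} for $I=0$. Otherwise, by (S3) and induction, it is enough to find a
finite cover and a closed analytic subset $Z'\subset Z$ of dimension $<e$ such
that $\pi^*\alpha$ extends to $T\setminus\pi^{-1}(Z')$.

Let $\beta\in H^{k+1}_Z(S)$ be the boundary of $\alpha$. Let $(R_i,\km_i)$ be the
completion of $A_{\kp_i}$. By Proposition \ref{onecomp} and (F), the class $\beta$
determines elements
$$\beta_i\in H^{k+1}_{\kp_i}(A_{\kp_i})\simeq H^{k+1}_{\km_i}(R_i).$$
By Lemma \ref{semiloc} (i) and Cohen's structure theorem, the residue fields of
$R_i$ at all its primes are finite extensions of fields in $\cF_n$. Corollary
\ref{prodloc} thus applies to $B:=\prod R_i$. It shows that $(\beta_i)$ comes from
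$H^{k+1}_J(B)$, for a finitely generated ideal $J$ with $JR_i$ primary to $\km_i$
for all $i$.

As $J$ is finitely generated, $J=\prod JR_i$. Lemma \ref{semiloc} (iv) therefore
gives an ideal of definition $I$ with $IB\subset J$, and $(\beta_i)$ also comes
from $H^{k+1}_{IB}(B)$. Lemma \ref{semiloc} (ii) and (iii), applied to the powers
of $I$, show that
$$\Sigma^{-1}A/I^l\Sigma^{-1}A\simeq\prod_iR_i/I^lR_i=B/I^lB
\quad\text{for all }l\geq1.$$
By (F), we get $H^{k+1}_I(\Sigma^{-1}A)\simeq H^{k+1}_{IB}(B)$. Consequently,
there are $g\in\Sigma$ and a single class $\gamma\in H^{k+1}_I(A[1/g])$ that
induces $\beta_i$ for every $i$.

By the definition of $\beta_i$, the classes $\gamma^{\an}$ and $\beta$ agree on
$S_{gg_i}$ for some $g_i\notin\kp_i$. Let $Z'$ be the union of the components of
$Z$ of dimension $<e$, of the singular locus of $Z$, and of the sets
$Z_i\cap\{gg_i=0\}$. This union is locally finite, so $Z'$ is a closed analytic
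subset of dimension $<e$. The set $Z\setminus Z'$ is the topological disjoint
union of the $Z_i\setminus Z'$. By excision, $\gamma^{\an}$ and $\beta$ have the
same image in
$$H^{k+1}_{Z\setminus Z'}(S\setminus Z')=
\prod_iH^{k+1}_{Z_i\setminus Z'}(S_{gg_i}\setminus Z').$$
Lemma \ref{alg} provides a finite cover of $A$ that kills $\gamma$. The
restriction of $\pi^*\beta$ to $T\setminus\pi^{-1}(Z')$ then vanishes, as a class
with supports. This means that $\pi^*\alpha$ extends to
$T\setminus\pi^{-1}(Z')$.
\end{proof}

\section{A generic comparison theorem over Stein threefolds}\label{s5}

\begin{thm}\label{crit}
If $\cF_n$ is bounded at every prime, then $\GC(n)$ holds.
\end{thm}

\begin{proof}
For $n\leq2$, the conclusion is \cite[Theorem 5.6]{Be2}. Since
$\cF_{n-1}\subset\cF_n$, we may assume by induction that $\GC(n-1)$ holds.

The proof of \cite[Theorem 5.6]{Be2} uses the hypothesis on the dimension only
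through \cite[Lemma 5.5]{Be2}, at its very end. Its Steps 1 and 2 reduce the
bijectivity of (\ref{gc}) to the case where $X=\Spec(\cO(S))$ and $\LL=\Z/m$,
without increasing $\dim S$. By the five lemma, we may take $m=p$ prime. Its
Step 3 then reduces us to the following statement. If $X$ is an affine \'etale
$\cO(S)$-scheme and $\alpha\in H^k(X^{\an})$ with $k\geq1$, there are a
nonzerodivisor $a$ and a surjective \'etale morphism of finite presentation
$X'\to X_{\cO(S)[1/a]}$ such that $\alpha$ dies on $(X')^{\an}$.

By \cite[Lemmas 3.11 and 1.2]{Be2}, we may replace $S$ with an analytic covering
and assume that $X=\Spec(\cO(S)[1/b])$ for a nonzerodivisor $b$. Apply Theorem
\ref{kill} to $Z:=\{b=0\}$ to get $\pi:T\to S$. Let $T'$ be the reduced union of
those irreducible components of $T$ that map onto irreducible components of $S$.
Then $T'\to S$ is a surjective analytic covering, and its degree is bounded
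because $\cO(T)$ is a finite $\cO(S)$-module. By \cite[Lemma 3.7]{Be2}, there is
a nonzerodivisor $a$, which we may take divisible by $b$, such that
$\cO(T')[1/a]$ is finite \'etale over $\cO(S)[1/a]$. As $\cO(S)\to\cO(T')$ is
injective, $X':=\Spec(\cO(T')[1/a])$ surjects onto $X_{\cO(S)[1/a]}$. It kills
$\alpha$, as required.
\end{proof}

Combining Theorems \ref{F3} and \ref{crit}, we obtain the comparison theorem.

\begin{thm}\label{gc3}
The maps (\ref{gc}) are bijective for all reduced Stein spaces of dimension
$\leq3$.
\end{thm}

\section{Cohomological dimension and the period-index problem}\label{s6}

\subsection{Cohomological dimension of fields of meromorphic functions}

\begin{prop}\label{lower}
Let $S$ be a connected normal Stein space of dimension $n\geq1$. Let $\cU$ be a
nonprincipal ultrafilter on $\N$, and let $K$ be the ultrapower of
$K_0:=\C(x_1,\dots,x_{n-1})$ along $\cU$. Then
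$\cd_p(\cM(S))\geq1+\cd_p(K)\geq n$.
\end{prop}

\begin{proof}
Choose a closed discrete sequence $(s_i)_{i\in\N}$ of distinct nonsingular points
of $S$, with local coordinates at each of them. The order of vanishing at $s_i$
is a discrete valuation with residue field $K_0$. The formula
$v(f):=(\mathrm{ord}_{s_i}f)_i$ defines a valuation on $\cM(S)$ with values in
the ultrapower $\Z^{\cU}$. By Theorem B, holomorphic functions on $S$ realize
arbitrary finite jets at all the $s_i$ simultaneously. So the value group of $v$
is all of $\Z^{\cU}$, and its residue field is $K$.

One has $\Z^{\cU}/m=\Z/m$ for all $m\geq1$, and $K$ contains $\C$. By tame
ramification theory, the absolute Galois group of the henselization of $\cM(S)$
at $v$ is the product of $\widehat\Z$ and of the absolute Galois group of $K$.
This gives the first inequality. Every finitely generated $K_0$-subalgebra of $K$
has a $K_0$-point, so $H^{n-1}(K_0)\to H^{n-1}(K)$ is injective. As
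$H^{n-1}(K_0)\neq0$, the second inequality follows.
\end{proof}

\begin{thm}\label{cd3}
Let $S$ be a connected normal Stein space of dimension $n\geq1$. If $\GC(n)$
holds, and in particular if $n=3$, then $\cd_p(\cM(S))=n$ for all primes $p$.
\end{thm}

\begin{proof}
A finite Galois module over $\cM(S)$ extends to a finite locally constant sheaf
$\LL$ on $\Spec(\cO(S)[1/b])$ for some $b\neq0$. By $\GC(n)$, its $k$-th
cohomology group is $\colim_aH^k(S_{ab},\LL^{\an})$. The Stein space $S_{ab}$ is
homotopy equivalent to a CW complex of dimension $\leq n$ \cite{Ha}, so this
group is zero for $k>n$. Proposition \ref{lower} gives the opposite inequality.
\end{proof}

\subsection{The real case}\label{sreal}

Let $G=\Z/2$ act on $S$ by an antiholomorphic involution.

\begin{thm}\label{real}
Assume that $S$ is a normal Stein threefold and that $S/G$ is connected. If $S^G$
contains a nonsingular point of $S$, then the field $\cM(S)^G$ can be ordered and
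has infinite cohomological dimension. Otherwise, it cannot be ordered and has
cohomological dimension $3$.
\end{thm}

\begin{proof}
In \cite{Be2}, Theorems 5.8 and 6.1 are deduced from Theorem 5.6 with no further
use of the dimension. By Theorem \ref{gc3}, they hold in dimension $3$. Applied to
$\Spec(\cO(S)^G)$, the second one states that four conditions are equivalent:
$\cd(\cM(S)^G)$ is finite; it is $\leq3$; the field $\cM(S)^G$ has no ordering;
some nonzerodivisor of $\cO(S)^G$ vanishes on $S^G$. By \cite[Lemma 1.1]{Be2}, the
last condition means that $S^G$ consists of singular points. Finally,
$\cd(\cM(S)^G)\geq3$ by Proposition \ref{lower}, because the field of meromorphic
functions on a connected component of $S$ is finite over $\cM(S)^G$.
\end{proof}

\subsection{Uniform bounds}

\begin{prop}\label{unif}
Assume that $\GC(n)$ holds. Then the fields $\cM(S)$, for $S$ a connected normal
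Stein space of dimension $n$, are bounded at every prime. So are the function
fields of complex algebraic varieties of dimension $n-1$.
\end{prop}

\begin{proof}
Both collections are stable under finite extensions. Suppose that the first is
not bounded at $p$. By Theorem \ref{cd3}, there are a fixed $k\geq1$, spaces
$(S_i)_{i\in\N}$ and classes $\alpha_i\in H^k(\cM(S_i))$ such that $\alpha_i$
survives in all extensions of degree $\leq i$. Set $S:=\coprod S_i$, so
$\cM(S)=\prod\cM(S_i)$. Applying $\GC(n)$ to $S$ and to the $S_i$ gives
$$H^k(\cM(S))=\colim_aH^k(S_a)=\prod_i\colim_{a_i}H^k((S_i)_{a_i})=
\prod_iH^k(\cM(S_i)).$$
By Lemma \ref{alg}, the class $(\alpha_i)$ dies on a finite cover of $\cM(S)$. If
this cover is generated by $N$ elements as a module, every $\alpha_i$ dies in an
extension of degree $\leq N$. This is a contradiction.

Now let $N$ be a bound for the first collection. Let $X$ be a projectively normal
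variety of dimension $n-1$, and let $S$ be its affine cone. Expansion at the
vertex gives inclusions $\C(X)\subset\cM(S)\subset\C(X)((t))$. A class of
$H^k(\C(X))$ with $k\geq1$ therefore dies in an extension $L((t'))$ of
$\C(X)((t))$ of degree $\leq N$. As $H^k(L)\to H^k(L((t')))$ is injective, it dies
in $L$, and $[L:\C(X)]\leq N$.
\end{proof}

\begin{thm}\label{pi}
For each prime $p$, there is an integer $c(p)$ such that $\cM(S)$ is
$p^{c(p)}$-bounded at $p$ for all connected normal Stein threefolds $S$. If
$\eta\in\Br(\cM(S))$ has period $p^r$, its index divides $p^{rc(p)}$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{gc3} and Proposition \ref{unif}.
For the second, split $p^{r-1}\eta$ by an extension of degree $\leq p^{c(p)}$, and
use induction on $r$. This shows that $\ind(\eta)\leq p^{rc(p)}$, and
$\ind(\eta)$ is a power of $p$.
\end{proof}

\end{document}
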